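\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,lmodern}
\usepackage[margin=28mm]{geometry}

\newtheorem{defi}{Definition}[section]
\newtheorem{theo}[defi]{Theorem}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{con}[defi]{Conjecture}
\newtheorem{obs}[defi]{Observation}
\newtheorem{cor}[defi]{Corollary}

\title{Edge-coloring projective planar $r$-graphs with no Petersen-minor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An $r$-graph is an $r$-regular graph in which at least $r$ edges leave each vertex set of odd cardinality. We prove for all $r$ that projective planar $r$-graphs with no Petersen-minor are $r$-edge colorable. This was known for $r\le 5$. In particular, every planar $r$-graph is $r$-edge colorable, which was conjectured by Seymour and known for $r\le 8$.
\end{abstract}

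\section{Introduction}

Graphs are finite and loopless, and parallel edges are allowed. The edges of the underlying simple graph $G_s$ of $G$ are called \emph{links}. The \emph{multiplicity} $\mu(e)$ of a link $e$ is the number of edges of $G$ that it represents. Links of multiplicity $1,2,3$ are \emph{single}, \emph{double} and \emph{triple}, and a link that is not single is \emph{multiple}. We write $d_s(v)$ for the degree of $v$ in $G_s$.

For $X\subseteq V(G)$, the \emph{cut} $\partial(X)$ consists of the edges with exactly one end in $X$. We also regard it as a set of links, but its size always counts edges. It is \emph{trivial} if one side is a single vertex. An $r$-regular graph is an \emph{$r$-graph} if $|\partial(X)|\ge r$ whenever $|X|$ is odd, and it is \emph{class $1$} if it has a proper $r$-edge coloring. The Petersen graph is denoted by $P$. The size of a face $f$ is $d(f)$, and we speak of $k$-faces and $k^+$-faces as usual. For graphs on surfaces see \cite{MT}.

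The following two conjectures are due to Seymour. For $r=3$ the first is equivalent to the 4-Color-Theorem, and the second is the cubic case of Tutte's $4$-flow conjecture, whose proof was recently completed in \cite{apex}.

\begin{con}[\cite{Sey}]\label{con:planar}
Every planar $r$-graph is class $1$.
\end{con}

\begin{con}[see \cite{DKK}]\label{con:minor}
Every $r$-graph with no Petersen-minor is class $1$.
\end{con}

Conjecture~\ref{con:planar} was proved for $r=4,5$ by Guenin \cite{Gue}, for $r=6$ by Dvo\v{r}\'ak, Kawarabayashi and Kr\'al' \cite{DKK}, for $r=7$ by Chudnovsky, Edwards, Kawarabayashi and Seymour \cite{CEKS}, and for $r=8$ by Chudnovsky, Edwards and Seymour \cite{CES}.

Inoue, Kawarabayashi, Miyashita, Mohar and Sonobe determined the $2$-connected projective planar graphs without a nowhere-zero $4$-flow. All of them have a $P$-minor, which gives the following statement.

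\begin{theo}[\cite{IKMMS}]\label{thm:flow}
Every bridgeless projective planar graph with no Petersen-minor has a nowhere-zero $4$-flow.
\end{theo}

Starting from the cubic case, Kidner, Steffen and Yu \cite{KSY} proved Conjecture~\ref{con:minor} for projective planar graphs when $r\le5$. Our main result removes the bound on $r$.

\begin{theo}\label{thm:main}
Let $r\ge1$ and let $G$ be a projective planar $r$-graph. If $G$ has no Petersen-minor, then $G$ is class $1$.
\end{theo}

\begin{cor}\label{cor:planar}
Conjecture~\ref{con:planar} is true for every $r$.
\end{cor}

The proof is by induction on $r$, and Theorem~\ref{thm:flow} is the only coloring theorem it uses. The $e$-colorings, swaps and mates below are variants of tools of Guenin \cite{Gue}, and the idea of drawing charge from faces with many single links follows \cite{DKK,CEKS,CES}.

The new ingredient is the recoloring theorem of Section~\ref{sec:rec}. It shows that all multiplicities in a minimum counterexample are at most $3$, however large $r$ is. Together with the consequences for small faces in Section~\ref{sec:faces}, this disposes of all $r\ge10$ at once. Sections~\ref{sec:45} and~\ref{sec:6} treat the remaining values by discharging. The step for $r\ge9$, which is the new part of Corollary~\ref{cor:planar}, is in Section~\ref{sec:8} and does not use the case analysis for smaller $r$.

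\subsection{Preliminaries}

Let $T\subseteq V(G)$ have even cardinality. A \emph{$T$-join} is an edge set whose vertices of odd degree are exactly those of $T$. A cut $\partial(X)$ is a \emph{$T$-cut} if $|X\cap T|$ is odd. A $T$-join meets a cut in an odd number of edges if and only if the cut is a $T$-cut.

We call $(G,T)$ an \emph{$r$-graft} if every $T$-cut has size at least $r$ and $|\partial(X)|\equiv r|X\cap T| \pmod 2$ for all $X$. A \emph{coloring} is a partition of $E(G)$ into $T$-joins $M_1,\dots,M_r$, and the edges of $M_i$ have \emph{color} $i$. A vertex is \emph{tight} if it lies in $T$ and has degree $r$, and \emph{loose} otherwise. Each color appears exactly once at a tight vertex. Hence Theorem~\ref{thm:main} is the case $T=V(G)$ of the next theorem.

\begin{theo}\label{thm:graft}
If $G$ is projective planar and has no Petersen-minor, then every $r$-graft $(G,T)$ has a coloring.
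\end{theo}

For $r=1$ the set $E(G)$ is a $T$-join. For $r=2$ a $T$-join exists, and its complement is another one. For $r=3$ the graph is bridgeless and $T$ is the set of vertices of odd degree. By Theorem~\ref{thm:flow} there is a nowhere-zero $\mathbb Z_2^2$-flow, and its three values define a coloring. The cases $r=4,5$ have to be proved again here, because the induction needs grafts.

When a connected set $X$ is contracted, we put the new vertex into $T$ if $|X\cap T|$ is odd. This turns an $r$-graft into an $r$-graft.

\begin{obs}\label{obs:lift}
Let $e$ be a link of an $r$-graft $G$. Each color class of a coloring of $G/e$ is a $T$-join of $G$ or becomes one when an edge of $e$ is added. The number $n$ of classes of the second kind has the parity of $\mu(e)$. If $n\le\mu(e)$, then $G$ has a coloring.
\end{obs}

Indeed, the parity is read off at an end of $e$, and surplus edges of $e$ can be colored in pairs.

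\begin{obs}\label{obs:cut}
Let $Q$ be a cut of a graph that is $2$-cell embedded in the sphere or the projective plane, and let $Q_0\subseteq Q$. If no face contains edges of both $Q_0$ and $Q\setminus Q_0$, then $Q_0$ is a cut.
\end{obs}

The duals of $Q_0$ and $Q\setminus Q_0$ are vertex-disjoint even subgraphs with null-homologous sum. Any two non-contractible circuits of the projective plane meet, so both subgraphs are null-homologous. This proves the observation.

\subsection{Minimum counterexamples}

Assume that Theorem~\ref{thm:graft} fails. Choose a counterexample $(G,T)$ which minimizes, in this order, $r$, the number of vertices, the number of links and the number of edges. Then $r\ge4$. Call a counterexample \emph{critical} if it has the same $r$ and the same number of vertices as $G$.

\begin{lem}\label{lem:crit}
A critical graft is $2$-connected, and its non-trivial $T$-cuts have size at least $r+2$.
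\end{lem}

\begin{proof}
Grafts on at most two vertices have colorings. If the graph is disconnected or has a cut vertex, it is the union of two smaller $r$-grafts, obtained by deletion or contraction, and their colorings together form a coloring.

Let $Q$ be a non-trivial $T$-cut of size $r$. Both sides are connected, since otherwise a proper subset of $Q$ is a $T$-cut. Contracting either side gives a smaller $r$-graft, in whose coloring each color appears once on $Q$. After renaming colors, the two colorings combine.
\end{proof}

We embed $G_s$ in the sphere if it is planar, and in the projective plane otherwise. All faces are then bounded by circuits \cite[Proposition 5.5.11]{MT}. For a link $e$ of a face $f$, the other face containing $e$ is denoted by $f_e$.

We use two ways to obtain a critical graft $G^-$ with underlying graph $G_s$, together with a nearby graft $G^+$ that has a coloring.

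\begin{description}
\item[$e$-colorings.] Add edges to a link $e$, two at a time. By Observation~\ref{obs:lift} we eventually reach a graft with a coloring. Let $G^+$ be the first one and $G^-$ its predecessor. We call $e$ \emph{raised}, and a coloring of $G^+$ is an \emph{$e$-coloring}.

\item[Swaps.] Let $C$ be a circuit of $G_s$ and let $L$ be a set of one, two or three of its links. We call $L$ \emph{admissible} if it is a matching, or if it contains a single link and any two adjacent links of $L$ meet in a loose vertex. A step deletes one edge from each link of $L$ and adds one edge to every other link of $C$. These links are \emph{lowered} and \emph{raised}, respectively.

A step changes the size of each cut by an even number which is at least $-2$. A cut that decreases contains two links of $L$, so it is non-trivial or surrounds a loose vertex. By Lemma~\ref{lem:crit}, we obtain an $r$-graft. Repeat the step until the graft has a coloring. This happens at the latest when a link disappears, and thus after one step if $L$ contains a single link. Let $G^+$ be the resulting graft and $G^-$ its predecessor.
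\end{description}

In both cases, let $\Delta(Q)$ be the size of a cut $Q$ in $G^+$ minus its size in $G^-$. Colors always refer to a coloring of $G^+$, whereas $\mu$ and the words single, double, triple, tight and loose refer to $G$. The \emph{$i$-cost} of a link is its multiplicity in $G^-$, decreased by one if it carries color $i$. A raised link $e$ costs at least $\mu(e)-1$, and a lowered link costs at least $1$.

\begin{lem}\label{lem:mate}
For every coloring of $G^+$ and every color $i$ there is a $T$-cut $Q_i$, the \emph{mate} of $i$, of total $i$-cost at most $r-3$ and with $\Delta(Q_i)\ge2$. If $\Delta(Q_i)=2$, then each color other than $i$ appears exactly once in $Q_i$, and $i$ appears at most once on each link of $Q_i$.
\end{lem}

\begin{proof}
Delete pairs of parallel edges from $M_i$ to obtain a $T$-join $J$ with at most one edge in each link. We may regard $J$ as a subset of $E(G^-)$. If $G^--J$ were an $(r-1)$-graft, it would have a coloring by the choice of $r$, and so would $G^-$. By parity, some $T$-cut $Q_i$ therefore has size at most $r-3$ in $G^--J$. In $G^+$ it has at most $r-3+\Delta(Q_i)$ edges outside $J$, and these include an edge of each of the other $r-1$ colors.
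\end{proof}

\section{Recoloring}\label{sec:rec}

The next lemma confines color permutations to regions bounded by at most three monochromatic walls. This is similar in spirit to the three-cop strategy of Aigner and Fromme \cite{AF}.

\begin{lem}\label{lem:wall}
Let $K$ be a plane graph with a vertex $z$ such that $B=K-z$ is connected. Let $a,b\in V(B)$ be joined to $z$ by two uncolored edges, and let all other edges have colors in a set $A$ with $1\in A$ and $|A|\ge6$. Suppose that
\begin{enumerate}
\item[(i)] at each vertex of $B$, all colors of $A$ occur with the same parity;
\item[(ii)] in the cyclic order at $z$, the colored edges form at most three monochromatic intervals, none of color $1$.
\end{enumerate}
Then the edges of $B$ can be recolored, keeping the parity of every color at every vertex, so that $B$ has an $a$-$b$ path without color $1$.
\end{lem}

\begin{proof}
We use induction on $|V(B)|$ and may assume $a\ne b$. Call a color \emph{free} if it does not occur at $z$. There are at least three free colors, including $1$, and by (i) we may permute them on $E(B)$.

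Let $(Y,W)$ be a partition of $V(B)$ into two connected sets which separates $a$ from $b$. By planarity, the edges from $z$ to $Y$ and those from $z$ to $W$ form complementary intervals. Call a side \emph{small} if the color changes at most once along its interval. By (ii), at least one side is small. A small side is a \emph{cap} if all edges between $Y$ and $W$ have the same free color, which we call the color of the cap.

If we contract $W\cup\{z\}$, the edges at the new vertex are those of the interval of $Y$, followed by the edges between $Y$ and $W$. So if $Y$ is a cap whose color is not $1$, the resulting graph satisfies (i) and (ii). The induction hypothesis then applies to the vertex of $\{a,b\}$ in $Y$ together with any vertex of $Y$ that has a neighbor in $W$.

Choose disjoint sets $Y_a,Y_b$ with $|Y_a|+|Y_b|$ maximum, where each $Y_x$ is empty or a cap containing $x$. Permute the free colors so that neither set has color $1$. We claim that a path without color $1$ leads from $Y_a\cup\{a\}$ to $Y_b\cup\{b\}$.

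If not, let $R$ be the set of vertices reached from $Y_a\cup\{a\}$ by such paths. Let $W$ be the component of $B-R$ containing $Y_b\cup\{b\}$, and let $Y=V(B)\setminus W$. Both sets are connected, and all edges between them have color $1$. Hence one of them is a cap of color $1$. It properly contains one of $Y_a,Y_b$ and is disjoint from the other, contrary to our choice.

A shortest such path has no edge inside $Y_a$ or $Y_b$. Applying the induction hypothesis to the non-empty caps extends it to an $a$-$b$ path without color $1$.
\end{proof}

\begin{theo}\label{thm:rec}
Let $H$ be a connected graph in the projective plane whose edges are partitioned into $T$-joins $M_1,\dots,M_r$. Let $E_0$ be a set of at least six edges joining $u$ and $v$, with pairwise different colors. Let $A$ be the set of these colors, partitioned into at most three classes. Suppose that every $T$-cut separating $u$ from $v$ has more than $r$ edges. Then there are two colors in the same class, say $1$ and $2$, and a second coloring such that
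\begin{enumerate}
\item no cut separating $u$ from $v$ contains each color other than $1$ exactly once;
\item the edges of $E_0$ keep their colors, and at each of $u$ and $v$ the other edges keep their colors, except that $1$ and $2$ may be exchanged on all of them.
\end{enumerate}
\end{theo}

\begin{proof}
For $i\in A$, an \emph{$i$-shore} is a set $X$ with $u\in X$ and $v\notin X$ such that $\partial(X)$ contains each color other than $i$ exactly once. Such a cut is a $T$-cut, so it contains color $i$ more than once. Thus $X$ determines $i$, which we call its color.

\medskip\noindent\emph{Step 1: orientations.}
Fix $k\in A$. For each $j\notin A$, take an Eulerian orientation of the even subgraph $M_j\cup M_k$ in which the edge of $M_k\cap E_0$ is directed from $u$ to $v$. Retain only the directions on $M_j$. We call the outcome a \emph{$k$-orientation}. A walk is \emph{legal} if it avoids $E_0$ and respects these directions. It is an \emph{$i$-walk} if it also avoids color $i$.

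Let $u\in X$ and $v\notin X$. If $\partial(X)$ has no edge of color $k$ outside $E_0$, then for each $j\notin A$ the number of edges of $M_j$ entering $X$ exceeds the number leaving $X$ by one. Hence, for $i\in A\setminus\{k\}$,
\begin{equation}\label{eq:shore}
X\text{ is an $i$-shore if and only if no $i$-walk leaves }X.
\end{equation}
So for statement 1 it suffices to find a coloring and a $2$-orientation with a $1$-walk from $u$ to $v$.

\medskip\noindent\emph{Step 2: cores.}
An $i$-shore $X$ is a \emph{core at $u$} if no $i$-shore $X_0\subsetneq X$ satisfies $\partial(X_0)\cap M_i\subseteq\partial(X)$. By \eqref{eq:shore}, in any $k$-orientation with $k\neq i$ this means that every vertex of $X$ is reached from $u$ by a legal walk inside $X$. In particular, cores are connected.

For a core $X$, let $\hat X$ be the complement of the component of $H-X$ containing $v$. Both $\hat X$ and its complement are connected. Moreover $\partial(\hat X)\subseteq\partial(X)$, so $\hat X$ is an $i$-shore. We call $X$ \emph{flat} if $H[\hat X]$ has no non-contractible circuit. Cores at $v$ are defined by exchanging $u$ and $v$ and reversing all directions. If $X$ and $X'$ are disjoint cores at $u$ and $v$, then $\hat X$ and $\hat X'$ are disjoint, so at least one of the two cores is flat.

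Choose disjoint sets $X,X'$ with $|X|+|X'|$ maximum, where $X$ is empty or a flat core at $u$, and $X'$ is empty or a flat core at $v$. Put $\hat\emptyset=\emptyset$. At least four colors of $A$ differ from the colors of $X$ and $X'$. Two of them lie in the same class, and we name them $1$ and $2$.

If $X\ne\emptyset$, then contracting the complement of $\hat X$ to a vertex $z$ gives a graph $K$ with a plane embedding. For each $j\notin A$, paint the faces of $K$ black and white so that the paint changes exactly across $M_j\cup M_2$. Direct these edges with black on the left, choosing black so that the edge in $E_0$ leaves $u$. Proceed symmetrically for $X'$. The cut of $\hat X$, and likewise that of $\hat X'$, contains just two edges of $M_j\cup M_2$, one of them in $E_0$. Hence these directions extend to a $2$-orientation of $H$.

\medskip\noindent\emph{Step 3: the middle.}
There is a $1$-walk from $X\cup\{u\}$ to $X'\cup\{v\}$. Otherwise, let $Y$ be the set of vertices reached from $X\cup\{u\}$ by $1$-walks, and $Y'$ the set of vertices from which a $1$-walk reaches $X'\cup\{v\}$. Then $Y$ and $Y'$ are disjoint cores of color $1$ which properly contain $X$ and $X'$. One of them is flat, contrary to the choice of $X$ and $X'$.

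Take such a walk with no inner vertex in $\hat X\cup\hat X'$. Its first vertex $b$ is $u$ if $X=\emptyset$. Otherwise $b$ is an end of an edge of $\partial(\hat X)\subseteq\partial(X)$ and lies in $X$. By symmetry, it remains to treat the case $X\neq\emptyset$ and to recolor inside $\hat X$ so that a $1$-walk leads from $u$ to $b$.

\medskip\noindent\emph{Step 4: inside a core.}
Consider the components of the spanning subgraph of $H[\hat X]$ formed by the colors in $A$. Since $X$ is a core, there is a legal $u$-$b$ path in $\hat X$. We can choose it to meet each component in a subpath or not at all. Let $B_0,\dots,B_q$ be the components it meets, in this order. It enters $B_p$ at $a_p$ and leaves it at $b_p$, where $a_0=u$ and $b_q=b$. Its edges between these components are directed edges, which we call \emph{arcs}.

Close the path to a circuit $Z$ of $K$ through $z$. The part of $Z$ outside $B_p$ is a curve through $z$. Therefore all arcs and all edges at $z$ lie in one face of $B_p$, and we can draw uncolored edges $za_p$ and $zb_p$ along this curve. Apart from $E_0$, all edges from $B_p$ to $z$ with a color in $A$ have the color of $X$. For $p\ge1$, Lemma~\ref{lem:wall} thus recolors $B_p$ with colors of $A$ so that an $a_p$-$b_p$ path avoids color $1$.

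For $p=0$ we may assume $b_0\ne u$. Disregard $E_0$, which changes the parity of all colors of $A$ at $u$. Choose a largest set $Y\subseteq V(B_0)\setminus\{u\}$ that is empty or has the following properties: it contains $b_0$, both $Y$ and $V(B_0)\setminus Y$ are connected in $B_0$, and all edges of $B_0$ between them have the same color. If this color is $1$, exchange $1$ and $2$ on $B_0$. As in the proof of Lemma~\ref{lem:wall}, the maximality of $Y$ gives a path without color $1$ from $u$ to $Y\cup\{b_0\}$. If $Y\ne\emptyset$, Lemma~\ref{lem:wall} applies to $Y$, with at most two intervals, and extends this path to $b_0$. These changes satisfy statement 2.

Finally, $M_2$ has been changed by an even subgraph of each $B_p$. Such a change repaints no face of $K$ within the face of $B_p$ that contains $z$. Hence the rule of Step 2, applied to the new coloring, gives the arcs and the edges at $z$ their old directions. The arcs and the new paths form the required $1$-walk.
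\end{proof}

For a set $E_0$ of links, write $\mu(E_0)$ for the sum of their multiplicities.

\begin{cor}\label{cor:five}
For an $e$-coloring let $E_0=\{e\}$. For a swap on $C$ with exactly two raised links, let $E_0$ consist of these two links and possibly one further link joining the two remaining paths of $C$. Let $A$ be the set of colors on $E_0$. Then every mate contains $E_0$ and no lowered link, no color appears twice on $E_0$, and
\[
\mu(E_0)+2\le|A|\le\min\{5,r\}.
\]
\end{cor}

\begin{proof}
Let $U$ and $U'$ be the two ends of $e$, or the vertex sets of the two paths. The cuts with $\Delta\ge2$ are exactly those with $U$ on one side and $U'$ on the other, and they have $\Delta=2$. So Lemma~\ref{lem:mate} gives everything except $|A|\le5$.

Suppose $|A|\ge6$. Contract $U$ and $U'$, which are connected in $G_s$. Apply Theorem~\ref{thm:rec}, with one class for each link of $E_0$. Its hypothesis on $T$-cuts holds because $G^-$ is an $r$-graft. If $1$ and $2$ were exchanged at the vertex corresponding to $U$, exchange them inside $U$ as well, and treat $U'$ likewise. Since $1$ and $2$ lie on the same link of $E_0$, this gives a coloring of $G^+$. In it, color $1$ has no mate, contrary to Lemma~\ref{lem:mate}.
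\end{proof}

\section{Structure of faces}\label{sec:faces}

\begin{lem}\label{lem:basic}
The graft $G$ has the following properties.
\begin{enumerate}
\item Each link has multiplicity at most $3$. Two links of a triangle, or two opposite links of a $4$-circuit, have total multiplicity at most $3$. For $r=4$ these bounds are $2$.
\item If two $3$-faces share a link, then all their links are single.
\item A $4$-face has at least two single links. If it has exactly two, they meet in a tight vertex.
\item No multiple link joins two loose vertices, and all vertices of a triangle are tight.
\item If $d_s(y)=2$, then $y$ is tight and its neighbors are loose. If $d_s(y)=3$ and $y$ is loose, then $y\in T$ and $y$ has no single link.
\end{enumerate}
\end{lem}

\begin{proof}
4.: Delete two parallel edges between loose vertices. For a loose vertex $y$ of a triangle $yab$, replace edges $ya$ and $yb$ by an edge $ab$. In both cases Lemma~\ref{lem:crit} shows that we obtain a smaller $r$-graft, and its coloring yields one of $G$.

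1--3.: Statement 1 follows from Corollary~\ref{cor:five}. Two adjacent $3$-faces do not have the same vertex set, since otherwise $G_s$ is a triangle and $|T|=3$. So their outer links form a $4$-circuit, and for statement 2 we include the common link in $E_0$. For statement 3, two single links meeting in a loose vertex form an admissible set, which would leave two raised double links.

5.: Let $y$ have at most three neighbors $a,b,c$, joined to it by $\alpha\ge\beta\ge\gamma\ge0$ edges. Suppose $y\notin T$. If $\alpha\ge\beta+\gamma$, then Observation~\ref{obs:lift} applies to $ya$. Otherwise delete $y$ and add $(\alpha+\beta-\gamma)/2$, $(\alpha+\gamma-\beta)/2$ and $(\beta+\gamma-\alpha)/2$ edges $ab$, $ac$ and $bc$. Putting $y$ on the side of the majority of $a,b,c$ shows that the result is an $r$-graft. It is projective planar. A subdivision of $P$ in it would omit a link of the triangle $abc$, and hence give a $P$-minor in a contraction of $G$. So it has a coloring, which we reroute through $y$, a contradiction.

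Thus $y\in T$. Suppose that $y$ has just two neighbors, named $a$ and $b$ in either order, and that $b$ is tight. In a coloring of $G/ya$ the edges $yb$ have different colors, so Observation~\ref{obs:lift} applies with $n=r-\mu(yb)\le\mu(ya)$. Hence both neighbors are loose, and $y$ is tight by statement 4.

Finally, let $y$ be loose with three neighbors and $\gamma=1$. Replace $yc$ and one edge $ya$ by an edge $ac$. This gives an $r$-graft with no more links and fewer edges. Its underlying graph arises from that of $G/ya$ by adding a path $ayb$ parallel to $ab$, and possibly deleting links. So it is projective planar with no $P$-minor, and its coloring yields one of $G$.
\end{proof}

Thus a $3$-face is either \emph{light}, with three single links, or \emph{heavy}, with one double and two single links.

Let $Q$ be a mate with $\Delta(Q)=2$. A \emph{channel} of $Q$ is a sequence $f_0,e_1,f_1,\dots,e_k,f_k$, where $e_1,\dots,e_k$ are distinct links of $Q$ and $e_p$ lies between the faces $f_{p-1}$ and $f_p$. We require that $f_1,\dots,f_{k-1}$ contain no further link of $Q$, and that every raised or lowered link of $Q$ belongs to the channel. The faces $f_0$ and $f_k$ are its \emph{ends}.

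The link $e$ of an $e$-coloring forms a channel. So do two raised links of a face, if they are the only links of $Q$ on it. So does the set $E_0$ of three links used above for two adjacent $3$-faces.

\begin{lem}\label{lem:channel}
Consider a channel of $Q_i$ such that $k=2$ or no color appears twice on it. Then $Q_i$ has links $h$ on $f_0$ and $h'$ on $f_k$ outside the channel. If no color appears twice, they can be chosen distinct.

Consequently, if the channel carries all colors, then $h$ and $h'$ are single links of color $i$. If it carries all colors but one, and none twice, then at least one of them is.
\end{lem}

\begin{proof}
Every face contains an even number of links of $Q_i$. If the statement fails, let $Q_0$ be the channel, together with the link $h=h'$ if there is one. Then $Q_0$ shares no face with $Q_i\setminus Q_0$, so it is a cut by Observation~\ref{obs:cut}. It contains some color exactly once and satisfies $\Delta(Q_0)=2$. Thus it is a $T$-cut of size at least $r+2$ in $G^+$. But it has at most two edges of color $i$ and at most $r-1$ other edges.
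\end{proof}

\begin{lem}\label{lem:full}
Suppose that all mates have a common channel which carries every color exactly once. Then each end contains, outside the channel, $r$ single links, one of each color. They can be chosen so that any of them which lies on a $3$-face is incident with a vertex whose degree in $G^+$ is larger than in $G$.
\end{lem}

\begin{proof}
Take the links given by Lemma~\ref{lem:channel}. In particular, the ends are not $3$-faces. If the link $h\in Q_i$ lies on a $3$-face, then $Q_i$ contains a second link of that face. This link is not in the channel, so it has color $i$ too. The common vertex of the two links is tight in $G$ but not in $G^+$.
\end{proof}

Call a pair of raised links \emph{clean} if no color appears twice on it.

\begin{lem}\label{lem:three}
Suppose that a swap on the boundary of a face $f$ has exactly three raised links, of total multiplicity at least $r$. Then each mate meets $f$ in exactly two links, both raised. Either one clean pair lies in at least $r-2$ mates, or there are two clean pairs such that every mate contains one of them.
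\end{lem}

\begin{proof}
A cut containing all three raised links also contains a lowered link, so it costs at least $r-2$. This gives the first statement. A pair that is not clean lies in at most one mate, so some pair is clean. If two pairs are clean, then the links of the third pair share at least three colors, because the three links carry at least $r+3$ edges in $G^+$. In this case the third pair lies in no mate.
\end{proof}

For $r=5$, the second part of the next lemma is close to a lemma of \cite{KSY}.

\begin{lem}\label{lem:odd}
Let $r=2k+1\in\{5,7\}$.
\begin{enumerate}
\item If all raised links of a swap have multiplicity $k$, then there are at least $r$ of them.
\item Let $e',e,e''$ be consecutive links of multiplicity $k$ on a face $f$, with four tight vertices. Then $f$ has a link of multiplicity less than $k$ which is disjoint from them. For $r=5$ it can be chosen on no $3$-face.
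\end{enumerate}
\end{lem}

\begin{proof}
1.: Since $Q_i$ costs at most $2k-2$, it contains exactly two raised links and no lowered one. Each of the two carries $k+1$ colors, and they share only $i$. So the symmetric difference of their color sets consists of all colors except $i$. These $r$ pairs form a graph on the raised links. If it has fewer than $r$ vertices, it contains a circuit of length less than $r$. Adding the symmetric differences along this circuit shows that its colors $i$ form either the empty set or the set of all colors, which is impossible.

2.: In an $e$-coloring $|A|=k+2$, so $k-1$ colors lie outside $A$. At the common vertex of $e$ and $e'$ there are $k+1$ edges not in $e$, and the colors occurring on them an odd number of times are exactly those outside $A$. The link $e'$ carries $k$ different colors, since its other end is tight. If it missed a color outside $A$, then this color would be on the remaining edge, and all $k$ colors of $e'$ would lie outside $A$. Thus $e'$, and likewise $e''$, carries all colors outside $A$.

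For $j\notin A$, the mate $Q_j$ contains a link $h\ne e$ of $f$, and $h$ carries only colors outside $A$. So $\mu(h)<k$, and $h$ is adjacent to neither $e'$ nor $e''$. If $r=5$ and $h$ lies on a $3$-face, then a second link of this face has color $j$. The two links meet in a vertex that is tight in $G^+$, a contradiction.
\end{proof}

\subsection*{Initial charge}

For a link $e$ at a vertex $v$, put
\[
\omega(v,e)=\frac12-\frac{\mu(e)}{r}\ \text{ if $v$ is tight},\qquad
\omega(v,e)=\frac12-\frac1{d_s(v)}\ \text{ if $v$ is loose}.
\]
The \emph{weight} of a link $e=uv$ is $\omega(e)=\omega(u,e)+\omega(v,e)$. The weight of the \emph{corner} of a face between consecutive links $e,e'$ at $v$ is $\omega(v,e)+\omega(v,e')$. The initial charge $\omega(f)$ of a face is the total weight of its links, or equivalently of its corners. Let $F$ be the set of faces. By Euler's formula,
\begin{equation}\label{eq:euler}
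\sum_{f\in F}\omega(f)=\sum_{v}(d_s(v)-2)<2|F|.
\end{equation}
For each $r$ we redistribute the charge so that every face has at least $2$, contrary to \eqref{eq:euler}.

By Lemma~\ref{lem:basic}, a loose vertex $v$ has $\omega(v,e)\ge\frac14$ unless $d_s(v)=3$. In that case $\omega(v,e)=\frac16$, $r\le7$, no link at $v$ is single, and for $r=7$ all links at $v$ are triple. In particular, every single link has weight at least $\frac12$.

For the face $f$ under consideration, $n_k$ is the number of its links of multiplicity $k$. We write $c_k$ for the number of its loose corners between a single link and a link of multiplicity $k$.

\section{The cases $r=4$ and $r=5$}\label{sec:45}

\subsection{Discharging for $r=4$}

All weights are non-negative. Each $3$-face is light and has charge $\frac32$. It receives $\frac16$ across each of its links.

Let $f$ share a link $e$ with a $3$-face. Apply Lemma~\ref{lem:full} to a swap on that $3$-face which raises $e$ and one more link. Then $f$ has four single links other than $e$, at most one of which lies on a $3$-face. So $f$ is not a $3$-face, and it keeps at least $3\cdot\frac12+2\cdot\frac13>2$.

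Every other $4^+$-face sends nothing and has at least four single links. If it has a double link, this follows from Lemma~\ref{lem:full}.

\subsection{Discharging for $r=5$}

Multiply all weights by $20$, so that each face needs $40$. A tight end of a single, double or triple link contributes $6$, $2$ or $-2$. A loose end contributes at least $\frac{10}3$, and at least $5$ if the vertex has a single link.

Call a face \emph{rich} if $n_1\ge5$. By Lemma~\ref{lem:full}, the face $f_e$ is rich in each of the following situations.
\begin{enumerate}
\item[(a)] The link $e$ is triple.
\item[(b)] A swap on the boundary of $f$ raises just one single and one double link, and $e$ is one of them. This covers all links of a heavy $3$-face $f$.
\item[(c)] The face $f$ is a $3$-face, and it shares a link other than $e$ with another $3$-face.
\end{enumerate}
The rules are as follows.
\begin{description}
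\item[R1] A rich face sends $4$ across each double link.
\item[R2] A heavy $3$-face receives $4$ across each single link.
\item[R3] A light $3$-face receives $4$ in equal parts across its links to $4^+$-faces.
\end{description}

\subsubsection*{$3$-faces}
Heavy and light $3$-faces start with $28$ and $36$. By (b) and (c) they send nothing and end with $40$. Moreover, at most $2$ passes through any link by R3.

\subsubsection*{Rich faces}
A double link keeps a non-negative amount. If a triple link meets a single link of $f$ in a tight vertex, we deduct the contribution $-2$ from that single link. If it meets a double link in a tight vertex, then its other end is loose by Lemma~\ref{lem:basic}. So triple links keep a non-negative amount too.

A single link now keeps at least $8$ if it lies on no $3$-face, and at least $6$ in any case. For a link of a heavy $3$-face, note that the end incident with the double link has no triple link.

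If $f$ shares a single link with a heavy $3$-face, then by Lemma~\ref{lem:full} it has five more single links, four of which lie on no $3$-face. It keeps at least $44$.

Otherwise each single link keeps at least $10$ before the deductions for triple links. If $n_3\le2$, then $f$ keeps at least $42$. If no single link lies on a $3$-face, it keeps at least $40$. In the remaining case, some single link $g$ on a $3$-face is disjoint from some triple link $e$ of $f$. Lemma~\ref{lem:full} for an $e$-coloring gives five single links other than $g$, three of which lie on no $3$-face. So $f$ keeps at least $3\cdot8+3\cdot6=42$.

\subsubsection*{The other $4^+$-faces}
Such a face has no triple link. It sends only $\frac43$ across each of, say, $t$ single links, and these have tight ends. Each single link keeps at least $10$, so let $n_1\le3$.

A corner between two double links has weight at least $4$, and one between a single and a double link at least $8$. A corner between two single links has weight $12$ if tight and at least $10$ if loose. After the payments, the corners on a maximal path of one, two or three single links therefore keep at least $\frac{44}3$, $\frac{76}3$ or $36$.

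If $n_1=3$, this gives $40$ when $d(f)\ge5$. A $4$-face with $n_1=3$ receives the missing $4$ by (b). A $4$-face with $n_1=2$ starts with at least $32$ by Lemma~\ref{lem:basic}. By (b), it receives $8$ and has $t=0$. So let $d(f)\ge5$ and $n_1\le2$.

In an $e$-coloring for a double link $e$ of $f$, the mate of the color missing on $e$ contains a single link of $f$. Hence $n_1\ge1$. If $n_1=1$, the same argument for a swap on an adjacent light $3$-face shows that $t=0$. Then $f$ keeps at least $12+4n_2$. If this is less than $40$, then $d(f)\le7$, and a maximum matching of the boundary containing the single link contradicts Lemma~\ref{lem:odd}(1).

Let $n_1=2$. If $n_2\ge5$, the bounds above give $40$. Otherwise, by Lemma~\ref{lem:odd}(1), the single links meet in a tight vertex. Then $f$ keeps at least $24+4n_2-\frac43t$. Each loose corner adds at least $2$, and at least $\frac83$ if it lies between two double links.

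If $d(f)=5$, some vertex is loose by Lemma~\ref{lem:odd}(2). Lower the two links of $f$ at this vertex and the link opposite to it. By (b), $f$ receives $4$ and $t\le1$, which suffices. If $d(f)=6$ and all vertices are tight, then $t=0$ by Lemma~\ref{lem:odd}(2). If $d(f)=6$ and some vertex is loose, its corner makes up for $\frac43t$.

\section{The cases $r\ge6$}\label{sec:6}

All weights are now non-negative. Call a face \emph{big} if $n_1\ge4$, and put $\delta=\frac12-\frac3r$. We use the following rules.
\begin{description}
\item[S1] ($6\le r\le9$) A big face sends $\omega(e)$ across each multiple link $e$, and $\omega(e)-\frac12$ across each single link $e$.
\item[S2] ($r=7$) Let $f$ be a heavy $3$-face with double link $e$ such that $f_e$ is not big. Then $f$ receives $\frac1{14}$ across each single link whose other face is not big.
\item[S3] ($r=8,9$) A face with $n_1=3$ sends $\delta$ across each multiple link.
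\end{description}
A big face keeps at least $2$. From now on $f$ is not big.

\subsection{Discharging for $r=6$}

Multiply all weights by $12$, so that each face needs $24$. A tight end of a single, double or triple link contributes $4$, $2$ or $0$. The face $f$ sends nothing, and
\[
\omega(f)\ge 8n_1+4n_2-2c_1+\beta .
\]
Here $\beta$ counts $2$ for each loose corner with one triple link and $4$ for each loose corner with two. If two triple links meet in a tight vertex, then both its neighbors are loose by Lemma~\ref{lem:basic}. So $\beta\ge4$ whenever two triple links of $f$ are consecutive.

\subsubsection*{$3$- and $4$-faces}
Light $3$-faces have $24$. So do $4$-faces at least, by Lemma~\ref{lem:basic}. Let $f$ be a heavy $3$-face with double link $e$. It starts with $20$, and receives $4$ if $f_e$ is big.

Otherwise, let $g$ be a single link of $f$, and raise $e$ and $g$. By Lemma~\ref{lem:channel}, each of the six colors appears on a single link of $f_e$ or on a single link of $f_g$ other than $g$. So $f_g$ is big and sends $2$. This holds for both choices of $g$.

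\subsubsection*{$5^+$-faces}

\begin{lem}\label{lem:six}
Let $L$ be an admissible set on $f$ which contains all single links, where $n_1\ge1$. Then at least two double links are raised. If exactly two are raised and $n_3\le5$, then $f$ receives at least $4$.
\end{lem}

\begin{proof}
Since $Q_i$ costs at most $3$, it meets $f$ in exactly two links. Both are raised, and one of them is a double link carrying $i$. So at least two double links $e,e'$ are raised. If there are only two, their color sets are complementary.

In this case, a triple link in a mate shares exactly one color with one of $e,e'$ and three with the other, so it lies in only one mate. Hence some mate contains both $e$ and $e'$. In each mate the two raised links carry all colors. By Lemma~\ref{lem:channel}, $n_1(f_e)+n_1(f_{e'})\ge7$, so one of these faces is big.
\end{proof}

If $n_3=0$, the initial charge suffices unless $f$ is a $5$-face with five double links. That face has at least $20$, and it receives $4$ by Lemmas~\ref{lem:three} and~\ref{lem:channel}.

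Let $f$ have a triple link $e$. In an $e$-coloring, the mate of the color missing on $e$ contains a single link of $f$. So $n_1\ge1$. Suppose that $f$ ends with less than $24$.

\emph{Case $n_1=3$.} Then $n_2=0$ and $c_1\ge1$. By Lemma~\ref{lem:six}, the single links do not form an admissible set. So they form a path and $c_1=1$. Two triple links are consecutive, and $\omega(f)\ge26$.

\emph{Case $n_1=2$.} Suppose first that the single links form an admissible set. Then $n_2\ge2$ by Lemma~\ref{lem:six}, so $n_2=2$ and $\omega(f)\ge22$. Either $f$ receives $4$, or $n_3\ge6$ and $\beta\ge4$.

So the single links meet in a tight vertex, and $n_2\le1$. If a double link is adjacent to one of them, then $\beta\ge4$, which suffices. Otherwise let $g$ be one single link, and lower the other one together with the double link, if there is one. No mate contains two raised triple links, so each meets $f$ in $g$ and one triple link. For the four colors not on $g$, this pair is clean and carries all colors. Hence $f_g$ is big.

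It follows that $f$ receives $2$ across $g$, or the other end of $g$ is loose and adds $2$ to $\beta$. The two choices of $g$ give $4$, which settles $n_2=1$. If $n_2=0$, there are two adjacent corners between triple links. One of them is loose and gives another $4$.

\emph{Case $n_1=1$.} Let $g$ be the single link. By Lemma~\ref{lem:six}, $n_2\in\{2,3\}$. If $n_2=3$, lower $g$ and a double link disjoint from it. Then $f$ receives $4$, or $n_3\ge6$ and $\beta\ge4$.

If $n_2=2$, both double links are adjacent to $g$ by Lemma~\ref{lem:six}. So the triple links form a path and $\beta\ge4$. With $L=\{g\}$, either $f$ receives $4$, or $n_3\ge6$. In the latter case at least two corners between triple links are loose, and $\beta\ge8$.

In each case $f$ ends with at least $24$, a contradiction.

\subsection{Discharging for $r=7$}

Multiply all weights by $14$, so that each face needs $28$. A tight end of a single, double or triple link contributes $5$, $3$ or $1$. Suppose that $f$ sends $1$ across $t$ links by S2. These links have tight ends. Before receiving anything, $f$ keeps at least
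\begin{equation}\label{eq:seven}
10n_1+6n_2+2n_3-t-3c_1-c_2+c_3 .
\end{equation}

\begin{lem}\label{lem:seven}
Let $e$ be a link of $f$. Either let $e$ be triple and $f'=f_e$, or let $e$ be a single link of a heavy $3$-face $f_e$ and $f'$ the face across its double link.
\begin{enumerate}
\item If $f$ has no single link other than $e$ and $n_2\le4$, then $n_2\ge1$ and $f'$ is big.
\item If $f$ has exactly one single link $g\ne e$ and $n_2\le2$, then $f'$ or $f_g$ is big.
\end{enumerate}
\end{lem}

\begin{proof}
Take an $e$-coloring, or the swap on $f_e$ raising $e$ and the double link. All mates have a common channel with ends $f$ and $f'$. It carries a set $A$ of five colors; let $j$ and $j'$ be the other two. For each color $i$, let $h_i$ be the link on $f$ given by Lemma~\ref{lem:channel}.

Call $i$ \emph{missing} if $f'$ has no single link of color $i$ outside the channel. If $h_i$ carries both $j$ and $j'$, then $i$ is not missing. So for a missing color $i$, either $h_i=g$, or $i\in A$ and $h_i$ is a double link carrying $i$. A double link serves at most one color in this way.

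1.: The link $h_j$ is a double link with colors $j,j'$. So at most three colors are missing.

2.: Suppose that $f'$ is not big, so that at least four colors are missing. At least two of them have $h_i=g$. Hence the color of $g$ is not in $A$; say it is $j$. Whenever $h_i=g$, any further link of $Q_i$ on $f$ would carry $j'$, and by parity there is none. So the channel extends through $f$ and $g$. By Lemma~\ref{lem:channel}, $f_g$ has a single link of color $i$ other than $g$, provided that $i$ is missing or $i=j'$.

This gives three such links at once, unless two double links of $f$ carry colors of $A$. In that case $h_{j'}=g$, and $j'$ is not missing by Lemma~\ref{lem:channel}. So $j'$ gives the third link. Together with $g$, the face $f_g$ has four single links.
\end{proof}

We also note a consequence of Lemmas~\ref{lem:three} and~\ref{lem:channel}.
\begin{itemize}
\item[$(*)$] If a swap on $f$ has exactly three raised links, none single and at most one double, then $f$ receives at least $6$ across a double link.
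\end{itemize}
Indeed, a clean pair must contain the double link, and it then carries all colors.

\subsubsection*{$3$- and $4$-faces, and faces with $n_1=3$}
By Lemma~\ref{lem:basic}, $3$-faces send nothing. A light one has $30$. A heavy one has $26$ and receives at least $2$ by S1 or S2. A $4$-face with $n_1=2$ has $c_1=0$ and keeps at least $30$.

Let $f$ be a $4^+$-face with $n_1=3$. If $c_1=2$, then $t=0$ and $c_2\le2$. If $c_1=1$, then $t+c_2\le4$, and if $c_1=0$, then $t+c_2\le6$. So $t+3c_1+c_2\le8$, and this sum is at most $6$ if $n_2=0$. Now \eqref{eq:seven} is at least $36-8$ for $n_2\geq1$, and at least $34-6$ for $n_2=0$.

From now on let $d(f)\ge5$ and $n_1\le2$, and suppose that \eqref{eq:seven} is less than $28$.

\subsubsection*{Faces with $n_1=2$}
If a vertex of a $5$-face is loose, we may lower the two links at it and the opposite link, provided that one of these three is single. By Corollary~\ref{cor:five}, the other two links then have total multiplicity at most $3$.

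Hence $c_1=1$ implies $d(f)\ge6$ and $t=0$. Then \eqref{eq:seven} forces $n_2=0$ and $n_3\le5$, contrary to Lemma~\ref{lem:odd}(1).

So $c_1=0$. Since $t+c_2\le2$ for $n_2=1$, and $t+c_2\le4$ in general, we get $n_2=0$ and $n_3\le4$. By Lemma~\ref{lem:odd}(1), the single links meet in a tight vertex. If $d(f)=5$, then all vertices are tight by the first paragraph, contrary to Lemma~\ref{lem:odd}(2).

If $d(f)=6$, then $t\ge1$. By Lemma~\ref{lem:seven}(2), the face across the other single link is big. So $t=1$, and $f$ receives at least $\frac32$, which suffices.

\subsubsection*{Faces with $n_1=1$}
Let $g$ be the single link. By \eqref{eq:seven}, $n_2\le2$. So $t=0$ by Lemma~\ref{lem:seven}(1).

Suppose $c_2\ge1$. Then $g$ and an adjacent double link form an admissible set. If $n_2=1$, then $n_3\le6$, contrary to Lemma~\ref{lem:odd}(1). If $n_2=2$, then $d(f)\le6$ and $\omega(f)\ge24$. We extend the set to $d(f)-3$ links and apply $(*)$.

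Now let $c_2=0$. If $10+6n_2+2n_3=26$, apply Lemma~\ref{lem:seven}(2) to a triple link. Then $f$ receives at least $2$ across this link, or at least $3-\frac32c_3$ across $g$. With \eqref{eq:seven}, both suffice.

Otherwise $3n_2+n_3\le7$. If $n_2=0$, lowering $g$ and a link disjoint from it contradicts Lemma~\ref{lem:odd}(1). If $n_2=1$, then $d(f)\le6$ and $\omega(f)\ge22$. Apply $(*)$ to a matching of $d(f)-3$ links containing $g$.

\subsubsection*{Faces with $n_1=0$}
Here $n_2\le4$. By Lemma~\ref{lem:seven}(1), $n_2\ge1$, and $f$ receives at least $2$ across each triple link. This gives at least $6n_2+4n_3$. That is enough unless $(n_2,n_3)$ is $(1,4)$, $(1,5)$, $(2,3)$ or $(3,2)$, and in these cases it is at least $22$. Each of these faces has a matching of $d(f)-3$ links that contains all double links but at most one. So $(*)$ gives another $6$.

\subsection{Discharging for $r\ge8$}\label{sec:8}

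We return to the unscaled weights. Single and double links have weight at least $\frac12$. By Lemma~\ref{lem:basic}, a $3$-face has charge at least $3-\frac8r\ge2$, and a $4$-face has at least $2$.

If $r\ge10$, then every link has weight at least $\frac25$. So all faces have charge at least $2$ without any redistribution.

Let $r\in\{8,9\}$. Every link and every corner has weight at least $2\delta$. Hence $f$ receives at least $\delta$ across a multiple link $e$ if $n_1(f_e)=3$, and at least $2\delta$ if $n_1(f_e)\ge4$.

\subsubsection*{Faces with $n_1=3$}
A $3$-face sends nothing. A larger face has at least four corners with a single link, each of weight at least $\frac12$. If $d(f)\ge5$, it keeps at least
\[
2+2\delta(d(f)-4)-\delta(d(f)-3)\ge2 .
\]
If $d(f)=4$, its double link has a tight end. The corner there has weight $\frac12+\delta$, so $f$ keeps at least $2$.

\subsubsection*{$5^+$-faces with $n_1\le2$}
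These faces send nothing. Suppose $\omega(f)<2$.

Consider a swap on $f$ which raises exactly three triple links or, for $r=8$, one double and two triple links. A clean pair carries at least $r-1$ colors. By Lemmas~\ref{lem:three} and~\ref{lem:channel}, either the numbers of single links in the faces across two raised links add up to at least $r-2\ge6$, or those across all three add up to at least $r\ge8$. In both cases $f$ receives at least $2\delta$.

If $r=8$ and all three raised links are triple, a clean pair carries all colors. Each mate on a clean pair then gives a single link at both ends. So the faces across two of the raised links are big, and $f$ receives at least $4\delta$.

For $r=9$, the face $f$ is a $5$-face with at least four triple links, and $\omega(f)\ge\frac53$. Lower a matching of two links so that three triple links are raised. Then $f$ receives at least $2\delta=\frac13$.

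For $r=8$, let $q=n_1+n_2$. Then $\omega(f)\ge(d(f)+q)/4$, so $d(f)+q\le7$.

If $q=2$, then $d(f)=5$ and $\omega(f)\ge\frac74$. Two single links meeting in a tight vertex would have weight at least $\frac58$ each, giving $\omega(f)\ge2$. So there is an admissible set of two links which leaves no single and at most one double link raised. Hence $f$ receives at least $2\delta=\frac14$.

If $q=1$, then $d(f)\le6$ and $\omega(f)\ge\frac32$. We can raise exactly three links, all triple, and $f$ receives at least $4\delta=\frac12$.

If $q=0$, take an $e$-coloring for any link $e$ of $f$. By Lemma~\ref{lem:channel}, either $f_e$ has a single link of color $i$, or $i\in A$ and $Q_i$ contains a link of $f$ other than $e$ that carries $i$ and two colors outside $A$. The mates of the three colors outside $A$ contain a link of $f$ with no color of $A$. So the second alternative holds for at most $\min\{5,d(f)-2\}$ colors, and
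\[
n_1(f_e)\ge\max\{3,10-d(f)\}.
\]
Thus $f$ receives at least $\frac14$ across each link if $d(f)\le6$, and at least $\frac18$ across each link if $d(f)=7$. This suffices.

\medskip
For every $r\ge4$, all faces end with charge at least $2$, which contradicts \eqref{eq:euler}. This proves Theorem~\ref{thm:graft}, and with it Theorem~\ref{thm:main}.

\section{Concluding remarks}

Several statements are known to be equivalent to Conjecture~\ref{con:planar} or to its restriction to odd $r$. These equivalences are due to Ma, Steffen, Wolf and Zhang \cite{MSWZ}, Naserasr \cite{Nas} and Lee \cite{Lee}, in the order of the list below. Corollary~\ref{cor:planar} therefore has the following consequences.

\begin{cor}
\begin{enumerate}
\item An $r$-graph is class $1$ if it has no $K_5$-minor, or no $K_{3,3}$-minor, or if its underlying simple graph has crossing number at most $1$.
\item Every planar graph of odd girth at least $2k+1$ has a homomorphism to the projective cube of dimension $2k$. This is the Cayley graph of $\mathbb Z_2^{2k}$ generated by the unit vectors and the all-one vector.
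\item The homogeneous cut semigroup of every $K_5$-minor-free graph is normal, as conjectured by Sturmfels and Sullivant \cite{SS}.
\end{enumerate}
\end{cor}

The hypothesis on the Petersen graph in Theorem~\ref{thm:main} cannot be dropped for any $r\ge3$. Adding $r-3$ perfect matchings of $P$ to $P$ gives a projective planar $r$-graph that is not class $1$; see \cite{KSY}. We do not classify all such graphs.

Conjecture~\ref{con:minor} remains open in general for $r\ge4$. Our proof uses the surface in Lemma~\ref{lem:wall}, Theorem~\ref{thm:rec}, Observation~\ref{obs:cut} and Euler's formula. Moreover, its base case for arbitrary graphs with no Petersen-minor would be the full $4$-flow conjecture, and not only the cubic case.

\end{document}
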